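\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\renewcommand{\proofname}{\upshape\bfseries Proof}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bC}{{\bf C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}
\title{\bf Generic Well-Posedness for Systems of\\ Variational Wave Equations}
\author{Claude}
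\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider strictly hyperbolic systems of wave equations in one space dimension, derived from a Lagrangian which is quadratic in $(u_t,u_x)$ with coefficients depending on $u$. The number of wave speeds is arbitrary, and no genuine nonlinearity or smallness is assumed. We prove that the Cauchy problem is globally well posed on a dense, invariant $G_\delta$ subset of the energy space $H^1\times L^2$. For data in this set the conservative solution is unique, never concentrates energy, and is stable in the $H^1\times L^2$ norm under arbitrary perturbations of the data. The proof embeds the equations in a relaxed system having a dense family of global smooth solutions. The additional energy carried by these solutions is then converted into oscillations, one characteristic family at a time, so that no three-wave resonance can occur.
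\end{abstract}

\section{Introduction}

This paper is concerned with global uniqueness and continuous dependence for the system of wave equations
\begin{equation}\label{EL}
(L_{u_t})_t+(L_{u_x})_x=L_u\,,\qquad
L\doteq\tfrac12\la \bA(u)u_t,u_t\ra+\la \bB(u)u_t,u_x\ra-\tfrac12\la \bC(u)u_x,u_x\ra ,
\end{equation}
where $u=u(t,x)\in\R^n$ and $x\in\R$. Our only assumption is the following.
\begin{itemize}
\item[{\bf (A)}] The matrices $\bA,\bB,\bC$ depend smoothly on $u\in\R^n$, and $\bA,\bC$ are symmetric and uniformly positive definite. For every $u$, the polynomial $\det(\lambda^2\bA-\lambda(\bB+\bB^T)-\bC)$ has $N=2n$ distinct roots $\lambda_1(u)<\dots<\lambda_N(u)$.
\end{itemize}
Smooth solutions conserve the energy
\begin{equation}\label{energy}
\frac12\int\Big[\la \bA(u)u_t,u_t\ra+\la \bC(u)u_x,u_x\ra\Big]dx ,
\end{equation}
but their gradient can blow up in finite time \cite{GHZ}. One thus looks for conservative weak solutions, with $(u,u_t)$ in the space $X\doteq H^1(\R;\R^n)\times L^2(\R;\R^n)$.

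For the scalar equation
\begin{equation}\label{scalar}
u_{tt}-c(u)(c(u)u_x)_x=0
\end{equation}
these solutions exist globally and are unique \cite{BCZ,BZ,HR}. Bressan and Chen proved that they are generically piecewise smooth \cite{BC0}, and found a transport metric for which the flow is Lipschitz continuous \cite{BC}. Extensions cover more general scalar equations \cite{CCDS} and director fields with equal splay and twist constants \cite{CCD,CCS,CZZ,ZZ10}. In all these cases there are exactly two characteristic speeds. Taking the two families of characteristics as coordinate lines, one arrives at a semilinear system.

Most systems (\ref{EL}) have more than two speeds. The basic example \cite{AH} is a nematic director field $(\cos\varphi,\sin\varphi\cos\psi,\sin\varphi\sin\psi)$ with elastic constants $k_1,k_2,k_3>0$, where
\begin{equation}\label{LC}
\begin{gathered}
L=\tfrac12\big(\varphi_t^2-c_1^2(\varphi)\varphi_x^2\big)+\tfrac12\sin^2\!\varphi\,\big(\psi_t^2-c_2^2(\varphi)\psi_x^2\big),\\
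c_j^2(\varphi)=k_j\sin^2\!\varphi+k_3\cos^2\!\varphi .
\end{gathered}
\end{equation}
The closest earlier work is that of Zhang and Zheng \cite{ZZ12}, who constructed conservative solutions for a model of this type and studied how the solutions so constructed depend on the data. We know of no uniqueness theorem in the literature which applies, after gradient blow up, to a coupled system with more than two speeds.

We shall prove that {\em every} system satisfying {\bf (A)} is globally well posed for generic data. Namely, there is a dense $G_\delta$ set $\G\subset X$ with the following properties.
\begin{itemize}
\item[(i)] Each datum in $\G$ yields exactly one conservative solution. This solution is defined for all $t\in\R$, remains in $\G$, and has the same energy (\ref{energy}) at every time.
\item[(ii)] If a sequence of data converges in $X$ to a point of $\G$, then any corresponding conservative solutions converge in the norm of $X$, uniformly on bounded time intervals.
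\end{itemize}
In particular, (\ref{EL}) generates a continuous group of homeomorphisms of $\G$.

Three obstacles separate this problem from the scalar one.
\begin{itemize}
\item No change of coordinates straightens all characteristic families. Hence there is no semilinear system from which uniqueness, or a dense family of regular solutions, can be read off.
\item Three distinct families can resonate: oscillations in two of them produce oscillations and a transfer of energy in the third \cite{JMR,MS}. For this reason the cubic terms in the energy balance are not weakly continuous.
\item Concentrated energy of one family exerts a force on the others. Taking limits, one has to multiply a singular measure by a function which is only in $L^2$.
\end{itemize}

Our argument goes as follows. Let $R_i$ be the amplitude of the $i$-th wave. We allow its energy density to exceed $R_i^2$ by an amount $\rho_i^2$, which can be regarded as the energy of oscillations of infinite frequency. The variable $z_i=R_i+{\rm i}\rho_i$ then solves a Riccati equation with real, integrable coefficients along characteristics. A real solution can reach infinity, but a solution in the upper half plane cannot. Therefore, when all $\rho_i$ are positive, the relaxed system has global smooth solutions, and these are stable.

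To return to (\ref{EL}), each $\rho_i$ must be replaced by true oscillations. If this were done for all families at the same frequency, resonances could destroy the stability. The key fact is that oscillations in a {\em single} family do not spread to the others, even through singularities. We can thus remove the $\rho_i$ one after the other, with frequencies $k_1\ll k_2\ll\dots\ll k_N$, keeping the set of all solutions of small diameter at each step. Baire's theorem then yields $\G$. The main results are:
\begin{itemize}
\item Theorem~\ref{t:smooth}, on global smooth solutions of the relaxed system and their stability.
\item Theorem~\ref{t:comp}, on limits of solutions with one oscillating family.
\item Theorem~\ref{t:main}, on generic well-posedness, with an application to (\ref{LC}) in Corollary~\ref{c:LC}.
\end{itemize}

Several ingredients have earlier sources. The regularizing effect of a positive density is known for the two-component Camassa--Holm system \cite{CI,GHR}. For (\ref{scalar}), our relaxed equations reduce to the system of Grunert and Reigstad \cite{GR}. The control of defects by Young measures and renormalization follows \cite{DL,ZZ03}. A combination of weak--strong stability with Baire's theorem was used by P.-L.~Lions for the two-dimensional Euler equations \cite[Chapter~4]{Lions}, where smooth data remain smooth. Since this fails for (\ref{EL}), the successive removal of the $\rho_i$ is essential here.

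We remark that the exceptional set cannot be dropped from (i)--(ii): already for (\ref{scalar}), some solutions concentrate energy \cite{BZ,HR}. Our method gives no modulus of continuity, and does not decide uniqueness for an individually prescribed datum.

\section{Conservative solutions to the wave system}

Set $p=u_x$, $v=u_t$, $w=(p,v)$. Together with $p_t=v_x$, the system (\ref{EL}) says that $\A_0w_t+\A_1w_x$ is a quadratic function of $w$, where
$$
\A_0\doteq\frac12\begin{pmatrix}\bC&0\\0&\bA\end{pmatrix},\qquad
\A_1\doteq\frac12\begin{pmatrix}0&-\bC\\-\bC&\bB+\bB^T\end{pmatrix}.
$$
Both matrices are symmetric, $\A_0$ is positive, and $\A_1$ is invertible. The $\lambda_i$ are the eigenvalues of $\A_0^{-1}\A_1$, hence they are real and nonzero. The eigenvectors have the form $w_i=(r_i,-\lambda_ir_i)$. We choose them smoothly on $\R^n$, with $\la\A_0w_i,w_j\ra=\delta_{ij}$, and define the amplitudes $R_i$ by
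\begin{equation}\label{Rdef}
u_x=\sum_iR_i\,r_i(u),\qquad v=-\sum_i\lambda_i(u)R_i\,r_i(u).
\end{equation}
Throughout the paper we write
$$\cL_if\doteq f_t+(\lambda_i(u)f)_x\,.$$

The energy density is $\la\A_0w,w\ra=\sum R_i^2$, with flux $\la\A_1w,w\ra=\sum\lambda_iR_i^2$. The momentum density is $-\la u_x,L_{u_t}\ra$, and its flux is the energy density. Since $(\bB+\bB^T)r_i=\lambda_i\bA r_i-\lambda_i^{-1}\bC r_i$, the symmetric bilinear form associated with the momentum density takes the value $\delta_{ij}/\lambda_i$ on $(w_i,w_j)$. For smooth solutions, the two conservation laws thus read
\begin{equation}\label{cons}
\sum_i\cL_i(R_i^2)=0,\qquad \sum_i\cL_i(R_i^2/\lambda_i)=0 .
\end{equation}
Define
\begin{equation}\label{coef}
\kappa_i\doteq\nabla\lambda_i\cdot r_i,\quad b_{ij}\doteq-\frac{\lambda_j}{\lambda_i}\nabla\lambda_i\cdot r_j,\quad
\alpha_i\doteq\sum_{j\ne i}(\nabla\lambda_i\cdot r_j)R_j,\quad \beta_i\doteq\sum_{j\ne i}b_{ij}R_j\,.
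\end{equation}
Notice that $\lambda_i(u)_x=\kappa_iR_i+\alpha_i$. Moreover, $\sum w_i\otimes w_i=\A_0^{-1}$ is block diagonal, so that $\sum\lambda_i\,r_i\otimes r_i=0$. Applying this matrix to $\nabla\lambda_j$ we find
\begin{equation}\label{ident}
\kappa_jr_j=\sum_{i\ne j}b_{ji}\,r_i\,.
\end{equation}

\begin{lemma}\label{l:str}
There are quadratic forms $\Gamma_i=\sum_{j<l,\ j,l\ne i}\gamma_{ijl}(u)R_jR_l$, with smooth coefficients and $\sum_iR_i\Gamma_i\equiv0$, such that smooth solutions of (\ref{EL}) satisfy
\begin{align}
\cL_iR_i&=\tfrac12\kappa_iR_i^2+\tfrac12(\alpha_i+\beta_i)R_i+S_i\,,\qquad
S_i\doteq\Gamma_i-\tfrac12\sum_{j\ne i}b_{ji}R_j^2\,,\label{Req}\\
\cL_i(R_i^2)&=\beta_iR_i^2+2S_iR_i\,.\label{Eeq}
\end{align}
\end{lemma}

\begin{proof}
After diagonalization, $Q_i\doteq R_{i,t}+\lambda_iR_{i,x}$ is a quadratic form in $R=(R_1,\dots,R_N)$. Hence $G_i\doteq\cL_i(R_i^2)=2R_iQ_i+(\kappa_iR_i+\alpha_i)R_i^2$ is a cubic form divisible by $R_i$. Every value of $(u,R)$ is attained by a local smooth solution. Therefore (\ref{cons}) yields the polynomial identities
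$$
\sum_iG_i=0,\qquad \sum_i\frac{G_i}{\lambda_i}=\sum_{i\ne j}\frac{\lambda_i-\lambda_j}{\lambda_i^2}\,(\nabla\lambda_i\cdot r_j)\,R_i^2R_j\,.
$$
The monomial $R_i^3$ can occur only in $G_i$, so its coefficient is zero. The monomial $R_i^2R_j$ can occur only in $G_i$ and $G_j$. By the first identity its two coefficients are opposite, and by the second they equal $b_{ij}$ and $-b_{ij}$. The remaining part of $G_i$ has the form $2R_i\Gamma_i$, and these parts add up to zero. This proves (\ref{Eeq}). Solving for $Q_i$ one obtains (\ref{Req}).
\end{proof}

The three-wave terms $\Gamma_i$ are absent when $N=2$.

By a {\em state} we mean a collection $\sigma=(u,v,\mu_1,\dots,\mu_N)$, where $(u,v)\in X$ and the $\mu_i$ are finite measures on $\R$ with $\mu_i\ge R_i^2\,dx$. Here $R_i$ is given by (\ref{Rdef}). Separating the singular parts, we write
\begin{equation}\label{state}
\mu_i=E_i\,dx+\mu_i^s\,,\qquad \rho_i\doteq(E_i-R_i^2)^{1/2},\qquad z_i\doteq R_i+{\rm i}\rho_i\,,\qquad \E\doteq\sum_i\mu_i(\R).
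\end{equation}
The state is {\em pure} if $\mu_i=R_i^2\,dx$ for all $i$. Pure states are identified with points of $X$.

We write $\sigma^k\wto\sigma$ if $(u^k,v^k)\wto(u,v)$ weakly in $X$ and $\int\phi\,d\mu_i^k\to\int\phi\,d\mu_i$ for every $i$ and every bounded continuous $\phi$. In this case $u^k\to u$ locally uniformly and $R_i^k\wto R_i$ in $L^2$. A {\em path} is a map $t\mapsto\sigma(t)$, defined on an interval and continuous for this convergence, such that $u_t=v$.

\begin{definition}\label{d:cons}
A path is a {\bf conservative solution} of (\ref{EL}) if the following holds.
\begin{itemize}
\item[(i)] The function $u$ satisfies (\ref{EL}) in the sense of distributions.
\item[(ii)] For a.e.~$t$ one has $\rho_i(t)=0$, and $\mu_i^s(t)$ is concentrated on the set where $\nabla\lambda_i(u)=0$.
\item[(iii)] For $i\neq j$, the products $R_i^2R_j$ are integrable on $I\times\R$ for each compact time interval $I$. Moreover $\cL_i\mu_i=\beta_iR_i^2+2S_iR_i$.
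\end{itemize}
\end{definition}

For (\ref{scalar}), up to a normalization, these are the conservative solutions considered in \cite{BC,BCZ}.

\section{Interaction estimates and relaxed solutions}

Along a path, on a compact time interval, the quantities $\|(u,v)\|_X$ and $\E$ are bounded by some constant $M$. Hence $u$ is bounded and H\"older continuous in $(t,x)$ with exponent $1/2$, and the speeds $\lambda_i(u)$ are uniformly separated, with constants depending only on $M$. All estimates below hold equally well backward in time.

A {\em source} is a measurable family of signed measures $f(t)$ whose total variation $\|f(t)\|$ is integrable in time. If $\omega(t)$ is a weakly continuous family of positive measures with bounded mass, and $\cL_i\omega=f$ is a source on $[0,\tau]$, we set
$$[\omega]\doteq\|\omega(0)\|+\int_0^\tau\|f(t)\|\,dt .$$
Clearly $\|\omega(t)\|\le[\omega]$. A {\em mollifier} is an even function $0\le\eta\in C_c^\infty(-1,1)$ with integral one, and $\eta_\ve(x)=\ve^{-1}\eta(x/\ve)$. Convolutions act on the variable $x$ only.

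The first estimate uses an interaction potential of Glimm--Bony type \cite{Bony}; compare the weights in \cite{BC}.

\begin{lemma}\label{l:int}
Let $\omega,\tilde\omega$ be as above, with $\cL_i\omega=f$, $\cL_j\tilde\omega=\tilde f$ and $i\ne j$. There are $C,\ve_0>0$, depending only on $M$, such that for every mollifier and every $\ve\le\ve_0$
\begin{equation}\label{inter}
\int_0^\tau\!\!\int(\eta_\ve*\tilde\omega)\,d\omega\,dt\le C[\omega][\tilde\omega].
\end{equation}
The product of the densities of the absolutely continuous parts of $\omega,\tilde\omega$ has integral at most $C[\omega][\tilde\omega]$.
\end{lemma}

\begin{proof}
By symmetry assume $\lambda_i>\lambda_j$. Choose $c,\ve_0>0$ so that $\lambda_i(u(t,x))-\lambda_j(u(t,y))\ge c$ for $|x-y|\le\ve_0$. Let $\theta(s)=\int_{-\infty}^s\eta_\ve$ and $Q(t)=\iint\theta(y-x)\,d\omega(x)\,d\tilde\omega(y)\ge0$. Then
$$
Q'(t)\le-c\int(\eta_\ve*\tilde\omega)\,d\omega+\|f(t)\|\,[\tilde\omega]+[\omega]\,\|\tilde f(t)\| .
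$$
An integration gives (\ref{inter}). The last statement follows from Fatou's lemma.
\end{proof}

We now replace each square $R_j^2$ in (\ref{Req}) by the measure $\mu_j$. A path is called {\em balanced} if
\begin{equation}\label{Rrel}
\cL_iR_i=F_i\doteq\tfrac12\kappa_i\mu_i-\tfrac12\sum_{j\ne i}b_{ji}\mu_j+\tfrac12(\alpha_i+\beta_i)R_i+\Gamma_i
\end{equation}
for every $i$, and each $G_i\doteq\cL_i\mu_i$ is a source on compact time intervals. To do the same in (\ref{Eeq}), we need to define the products $R_j\mu_i$.

\begin{lemma}\label{l:trace}
Let $\sigma$ be a balanced path on $[0,\tau]$ and let $i\ne j$. As $\ve\to0$, the functions $\eta_\ve*R_j$ converge weakly in $L^2(\mu_i\,dt)$ to a limit $R_j^{(i)}$, independent of the mollifier. This limit equals $R_j$ almost everywhere w.r.t.~$E_i\,dx\,dt$, and
\begin{equation}\label{trace}
\int_0^\tau\!\!\int|R_j^{(i)}|^2\,d\mu_i\,dt\le C[\mu_i][\mu_j],
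\end{equation}
with $C$ as in (\ref{inter}). Set $R_j\mu_i\doteq R_j^{(i)}\mu_i$. If $\sigma^k$ are balanced paths with uniform bounds on $M$ and on all $[\mu_l^k]$, and $\sigma^k(t)\wto\sigma(t)$ for every $t$, then $R_j^k\mu_i^k\wto R_j\mu_i$ as measures on $]0,\tau[\,\times\R$.
\end{lemma}

\begin{proof}
{\bf 1.} Since $(\eta_\ve*|R_j|)^2\le\eta_\ve*\mu_j$, Lemma~\ref{l:int} gives
\begin{equation}\label{tr1}
\iint(\eta_\ve*|R_j|)^2\,d\mu_i\,dt\le C[\mu_i][\mu_j].
\end{equation}
Let $\eta,\tilde\eta$ be mollifiers, let $\delta\le\ve\le\ve_0/2$, and let $\phi\in C^1_c(]0,\tau[\,\times\R)$. We claim that
\begin{equation}\label{tr2}
\left|\iint\phi\,(\lambda_i-\lambda_j)\,(\eta_\ve*R_j-\tilde\eta_\delta*R_j)\,d\mu_i\,dt\right|\le C\|\phi\|_{C^1}\,\ve^{1/2},
\end{equation}
where $C$ depends only on $\tau$, $M$ and the $[\mu_l]$.

Let $K(x)=\int_{-\infty}^x(\eta_\ve-\tilde\eta_\delta)$. This function is odd, supported in $[-\ve,\ve]$, and $|K|\le1$. We test the equation for $\mu_i$ with $\phi\,(K*R_j)$. Using (\ref{Rrel}), and writing $\lambda_i(x)$ for $\lambda_i(u(t,x))$, we obtain
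\begin{align*}
0={}&\iiint\phi(t,x)K'(x-y)\big(\lambda_i(x)-\lambda_j(y)\big)R_j(y)\,dy\,d\mu_i(x)\,dt\\
&+\iint(K*R_j)\big[(\phi_t+\lambda_i\phi_x)\,d\mu_i+\phi\,dG_i\big]dt+\iint\phi\,(K*F_j)\,d\mu_i\,dt .
\end{align*}
By H\"older continuity and (\ref{tr1}), the first integral differs from the one in (\ref{tr2}) by $O(\ve^{1/2})$. The second is $O(\ve^{1/2})$ because $\|K\|_{L^2}\le(2\ve)^{1/2}$.

For the third, write $F_j=f+\sum_la_l(u)\mu_l$. Here $f$ is a combination of products $R_lR_m$ with $l\ne m$, hence is bounded in $L^2$ by Lemma~\ref{l:int}. Its contribution is again $O(\ve^{1/2})$. The terms with $l\ne i$ contribute $O(\ve)$ by (\ref{inter}), since $|K|\le C\ve\,\eta^0_{2\ve}$ for a fixed mollifier $\eta^0$. Finally, since $K$ is odd, the term with $l=i$ equals
$$
\frac12\iiint K(x-y)\big[\phi(x)a_i(y)-\phi(y)a_i(x)\big]\,d\mu_i(y)\,d\mu_i(x)\,dt=O(\ve^{1/2}).
$$
This proves (\ref{tr2}).

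\step2 The functions $\phi\,(\lambda_i-\lambda_j)$ are dense in $L^2(\mu_i\,dt)$. Thus (\ref{tr1})--(\ref{tr2}) yield the weak limit, its independence of $\eta$, and (\ref{trace}). On the absolutely continuous part the limit is $R_j$, because $\eta_\ve*R_j\to R_j$ Lebesgue a.e.

For a sequence $\sigma^k$ and fixed $\ve$, the integrals $\iint\phi\,(\lambda_i-\lambda_j)(u^k)\,(\eta_\ve*R_j^k)\,d\mu_i^k\,dt$ converge to the corresponding integral for $\sigma$. Since (\ref{tr2}) is uniform in $k$, the bounded measures $(\lambda_i-\lambda_j)(u^k)R_j^k\mu_i^k$ converge to $(\lambda_i-\lambda_j)(u)R_j\mu_i$. The factor can be removed because $u^k\to u$ locally uniformly.
\end{proof}

\begin{definition}\label{d:rel}
A {\bf relaxed solution} is a balanced path such that, for every $i$,
\begin{equation}\label{Erel}
\cL_i\mu_i=\sum_{j\ne i}\big(b_{ij}R_j\mu_i-b_{ji}R_i\mu_j\big)+2R_i\Gamma_i\,.
\end{equation}
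It is called global if it is defined for all $t\in\R$.
\end{definition}

\begin{lemma}\label{l:apr}
(a) Every conservative solution is a relaxed solution. A relaxed solution which is pure at all times is conservative.

(b) Along a relaxed solution the energy $\E$ is constant. For $|t|\le T$ one has
\begin{equation}\label{apr}
\sup_t\|(u,v)(t)\|_X+\sum_{i\ne j}\iint E_iE_j\,dx\,dt+\sum_i\int\|G_i(t)\|^2\,dt\le C,
\end{equation}
where $C$ depends only on $T$ and on bounds for $\E$ and $\|u(0)\|_{L^2}$. If $\Lambda$ is a bound for the speeds, then
\begin{equation}\label{tight}
\sum_i\mu_i(t)\big(\{|x|>a+\Lambda|t|\}\big)\le\sum_i\mu_i(0)\big(\{|x|>a\}\big)\qquad\hbox{for all }a>0 .
\end{equation}
\end{lemma}

\begin{proof}
{\bf 1.} The equations (\ref{Req}) are obtained from (\ref{EL}) and $p_t=v_x$ by multiplication with an invertible matrix function of $u$, followed by the product rule. This remains legitimate along any path: the multiplier is continuous and in $H^1_{loc}$, while densities and fluxes are in $L^2$ and the right hand sides are in $L^1$. Hence (\ref{EL}) and (\ref{Req}) are equivalent.

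By (\ref{coef}), the coefficients $\kappa_i$ and $b_{ij}$ vanish where $\nabla\lambda_i=0$. Under condition (ii) of Definition~\ref{d:cons}, the equation (\ref{Rrel}) thus reduces to (\ref{Req}), and the right hand side of (\ref{Erel}) reduces to that of (\ref{Eeq}). This proves (a); the integrability of $R_i^2R_j$ in the converse statement follows from (\ref{trace}).

\step2 The right hand sides of (\ref{Erel}) add up to zero. This yields the conservation of $\E$, hence the bound on $\|(u,v)\|_X$, and also (\ref{tight}). On a time interval of length $\tau$, set $Z\doteq\sum_i[\mu_i]<\infty$. We have
$$\|R_j\mu_i(t)\|^2\le\E\int|R_j^{(i)}|^2d\mu_i\,,\qquad \|R_iR_jR_l(t)\|_{L^1}^2\le\E\int E_jE_l\,dx .$$
Lemmas~\ref{l:int} and~\ref{l:trace} give $\int\|G_i\|^2dt\le CZ^2$. Therefore $Z\le\E+C\tau^{1/2}Z$, and $Z\le2\E$ for a fixed small $\tau$. Covering $[-T,T]$ with such intervals we obtain (\ref{apr}).
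\end{proof}

\section{Evolution of the energy defect}

In this section we derive an equation for $\rho_i$ and related quantities. We begin with a chain rule in the spirit of \cite{DL}, which allows one unknown to be a measure. Let $\M$ be the space of measures $f$ on $\R$ with finite norm $\int(1+x^2)^{-1}d|f|$. It contains the finite measures, $L^2$ and $L^\infty$.

Fix a path on a compact time interval and write $\lambda=\lambda_i(u)$. Consider two functions $R,\rho$ and a measure $\mu=E\,dx+\mu^s$, bounded in $\M$, with $E\ge R^2+\rho^2$ and $\mu^s\ge0$ at each time. Assume that $y\doteq(R,\rho,\mu)$ is continuous in time in the sense of distributions, and that
$$y_t+(\lambda y)_x=f,\qquad \int\|f(t)\|_\M\,dt<\infty .$$
Set $y^a\doteq(R,\rho,E)$. Let $f^a$ be the density of the absolutely continuous part of $f$, and let $f^*$ be the part of $f$ which is singular w.r.t.~both $dx\,dt$ and $\mu\,dt$.

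\begin{lemma}\label{l:chain}
Let $h(t,x,y)$ be $C^1$ near the set $\{E\ge R^2+\rho^2\}$, with bounded support in $x$, and equal to zero for $E\ge K$. Then, for all $t_1<t_2$,
\begin{equation}\label{chain}
\left[\int h(t,x,y^a)\,dx\right]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big\{h_t+\lambda h_x+\lambda_xh+h_y\cdot(f^a-\lambda_xy^a)\Big\}\,dx\,dt+{\rm err},
\end{equation}
where $|{\rm err}|\le\sum_{m=1}^3\iint\sup_y|h_{y_m}(t,x,y)|\,d|f_m^*|$.
\end{lemma}

\begin{proof}
Let $P_\ve(x)=\ve/(\pi(x^2+\ve^2))$ and $y_\ve=P_\ve*y$. By Jensen's inequality, $y_\ve$ takes values in $\{E\ge R^2+\rho^2\}$. Moreover,
$$
y_{\ve,t}+\lambda y_{\ve,x}=P_\ve*f+c_\ve\,,\qquad
c_\ve(x)\doteq\int\frac{\lambda(x)-\lambda(x')}{x-x'}\,(x-x')P_\ve'(x-x')\,dy(x').
$$
Hence
$$\frac d{dt}\int h(t,x,y_\ve)\,dx=\int\Big\{h_t+\lambda h_x+\lambda_xh+h_y\cdot(P_\ve*f+c_\ve)\Big\}dx .$$
We let $\ve\to0$. At every time, $y_\ve\to y^a$ for a.e.~$x$. In addition, $P_\ve*f^a\to f^a$ in $L^1_{loc}$.

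The kernel $xP_\ve'(x)$ has integral $-1$, and its modulus is at most $2P_\ve(x)$. The difference quotients of $\lambda$ at $x$ are bounded by the maximal function ${\mathfrak m}(t,x)$ of $\lambda_x(t,\cdot)$, which is bounded in $L^2(\R)$. By Lebesgue's differentiation theorem, $c_\ve\to-\lambda_xy^a$ almost everywhere. Where $h_y(t,x,y_\ve)\ne0$ we have $P_\ve*\mu\le K$, and therefore $|c_\ve|\le2{\mathfrak m}\,P_\ve*|y|\le C_K{\mathfrak m}$. The commutator term thus passes to the limit by dominated convergence.

The singular part $f^s$ of $f$ contributes $\iint g_\ve\cdot df^s$, where $g_\ve\doteq P_\ve*(h_y(t,\cdot,y_\ve))$ satisfies $|g_\ve|\le C/(1+x^2)$. At every point, $\limsup|g_{\ve,m}|\le\sup_y|h_{y_m}|$. At $\mu^s(t)$-almost every $x$ one has $\ve^{-1}\mu([x-\ve,x+\ve])\to\infty$. For each fixed $a$ and all small $\ve$, this implies $P_\ve*\mu>K$ on $[x-a\ve,x+a\ve]$. Hence $g_\ve\to0$ at these points, and only $f^*$ contributes in the limit.
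\end{proof}

\begin{lemma}\label{l:def}
Let $\sigma$ be a balanced path and fix $i$. Let $\bar\rho(t)$ be weakly continuous in $L^2$, with $0\le\bar\rho\le\rho_i$ and $\cL_i\bar\rho=\frac12(\alpha_i+\beta_i)\bar\rho$. Set $D\doteq(\rho_i^2-\bar\rho^2)^{1/2}$. Assume that (\ref{Erel}) holds with an additional term $2J$ on the right hand side, where $|J|\le gD$ for some $g\in L^1$. Then $D(t)$ is weakly continuous in $L^2$ and
\begin{equation}\label{Deq}
\cL_iD=\tfrac12(\alpha_i+\beta_i)D+J/D ,
\end{equation}
where the quotient is zero on the set $\{D=0\}$.
\end{lemma}

\begin{proof}
{\bf 1.} We drop the index $i$ and set $s\doteq-\frac12\sum_{j\ne i}b_{ji}\mu_j$. Let $\simeq$ denote equality up to a source which is absolutely continuous w.r.t.~$\mu^s\,dt$. Then
$$\cL R\simeq s+f_1,\qquad \cL\bar\rho=f_2,\qquad \cL\mu\simeq2Rs+f_3,$$
where $Rs$ is defined by Lemma~\ref{l:trace} and
$$
f_1\doteq\tfrac12\kappa E+\tfrac12(\alpha+\beta)R+\Gamma,\qquad f_2\doteq\tfrac12(\alpha+\beta)\bar\rho,\qquad f_3\doteq\beta E+2R\Gamma+2J .
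$$
The measure $s$ would produce an error in (\ref{chain}). We remove it by a translation of $R$. Define
$$
m_j(t,x)\doteq\mu_j(t)\big(]-\infty,x]\big),\qquad Y\doteq-\sum_{j\ne i}\frac{b_{ji}(u)}{2(\lambda_i(u)-\lambda_j(u))}\,m_j\,.
$$
The function $Y$ is bounded, and continuous in time with values in $L^2_{loc}$. Since $m_{j,x}=\mu_j$ and $m_{j,t}+\lambda_j\mu_j=G_j(t)(]-\infty,x])$, we have
$$\cL Y=s+e,\qquad e\in L^1_t(L^2+L^\infty).$$

\step2 Set $\tilde R\doteq R-Y$ and $W\doteq\tilde R^2-R^2=Y^2-2RY$. To compute $\cL W$, let a subscript $\ve$ denote convolution with $\eta_\ve$. Since $\lambda_x,R\in L^\infty_tL^2_x$ and $Y\in L^\infty$, the commutator lemma \cite[Lemma~II.1]{DL} gives
$$\cL R_\ve-(\cL R)_\ve\to0\ \hbox{ in }L^1_{loc}\,,\qquad \cL Y_\ve-(\cL Y)_\ve\to0\ \hbox{ in }L^1_tL^2_{loc}\,.$$
By the rule $\cL(ab)=a\cL b+b\cL a-\lambda_xab$, it follows that
$$
\cL(Y_\ve^2-2R_\ve Y_\ve)=-2R_\ve s_\ve-2\tilde R_\ve e_\ve-Y_\ve(2f_1+\kappa\mu^s)_\ve-\lambda_x(Y_\ve^2-2R_\ve Y_\ve)+o(1).
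$$
For a test function $\phi$ we have $\iint\phi R_\ve s_\ve=\iint\eta_\ve*(\phi R_\ve)\,ds\,dt$. Moreover $\eta_\ve*(\phi R_\ve)=\phi\,(\eta_\ve*\eta_\ve*R)+O(\ve^{1/2})$ uniformly, because $|R_\ve|\le C\ve^{-1/2}$. Hence $R_\ve s_\ve\to Rs$ by Lemma~\ref{l:trace}. Every weak limit of $Y_\ve(\kappa\mu^s)_\ve$ is bounded by $C\mu^s$. Therefore
$$\cL W\simeq-2Rs-2\tilde Re-2Yf_1-\lambda_xW .$$
For $\tilde\mu\doteq\mu+W\,dx$, the terms containing $s$ cancel:
$$
\cL\tilde R\simeq\tilde f_1\doteq f_1-e,\qquad \cL\tilde\mu\simeq\tilde f_3\doteq f_3-2\tilde Re-2Yf_1-\lambda_xW .
$$
Thus Lemma~\ref{l:chain} applies to $(\tilde R,\bar\rho,\tilde\mu)$ with no error term.

\step3 Put $\tilde E=E+W$, so that $D^2=\tilde E-\tilde R^2-\bar\rho^2$. For this function, the last term in the integrand of (\ref{chain}) is
\begin{align*}
&\tilde f_3-2\tilde R\tilde f_1-2\bar\rho f_2-\lambda_x(\tilde E-2\tilde R^2-2\bar\rho^2)\\
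&\qquad=f_3-2Rf_1-2\bar\rho f_2-(\kappa R+\alpha)(E-2R^2-2\bar\rho^2)=(\beta-\alpha-2\kappa R)D^2+2J .
\end{align*}
Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use (\ref{chain}) with $h=\phi(t,x)\chi(\tilde E/K)D_\delta$, where $D_\delta=(D^2+\delta^2)^{1/2}$. As $\delta\to0$, dominated convergence gives
$$
\frac{(\beta-\alpha-2\kappa R)D^2+2J}{2D_\delta}+(\kappa R+\alpha)D_\delta\ \to\ \frac{\alpha+\beta}2D+\frac JD\qquad\hbox{in }L^1_{loc}\,.
$$
The term coming from the cutoff converges to $K^{-1}\chi'(\tilde E/K)\,D\,(\tilde f_3-\lambda_x\tilde E)$. Since $D^2\le\tilde E$, its modulus is at most $CK^{-1/2}|\tilde f_3|+C|\lambda_x|D\,{\bf 1}_{\{\tilde E\ge K\}}$, which tends to zero in $L^1_{loc}$ as $K\to\infty$. We thus obtain (\ref{Deq}), in integral form between any two times. As $D(t)$ is bounded in $L^2$, this also proves its weak continuity.
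\end{proof}

Taking $\bar\rho=0$ and $J=0$, we see that for every relaxed solution $\rho_i(t)$ is weakly continuous in $L^2$ and
\begin{equation}\label{rho}
\cL_i\rho_i=\tfrac12(\alpha_i+\beta_i)\rho_i\,.
\end{equation}
The coefficient on the right involves only waves of the other families. The next lemma takes advantage of this.

\begin{lemma}\label{l:gron}
Let $\sigma$ be a balanced path and ${\mathcal J}\subseteq\{1,\dots,N\}$. For $j\in{\mathcal J}$, let $D_j(t)\ge0$ be weakly continuous in $L^2$, with $D_j(0)=0$. If
$$\sum_{j\in{\mathcal J}}|\cL_jD_j|\le C\sum_{j\in{\mathcal J}}\sum_{l\ne j}D_jE_l^{1/2},$$
then $D_j(t)=0$ for all $t$ and all $j\in{\mathcal J}$.
\end{lemma}

\begin{proof}
The right hand side is integrable, so $Z\doteq\sum_{j\in{\mathcal J}}[D_j]$ is finite on $[0,\tau]$. Testing with $\chi(x/a)$ and letting $a\to\infty$, we get $\|D_j(t)\|_{L^1}\le Z$. By Lemma~\ref{l:int},
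$$
Z\le C\sum_{j\in{\mathcal J}}\sum_{l\ne j}\Big(\iint D_j\Big)^{1/2}\Big(\iint D_jE_l\Big)^{1/2}\le C\tau^{1/2}Z .
$$
Hence $Z=0$ for $\tau$ small. On any compact time interval the argument can be repeated with the same $\tau$.
\end{proof}

\section{Global smooth solutions of the relaxed system}

Let $H^\infty=\bigcap_mH^m$. A state is {\em smooth} if $u,v,\rho_i\in H^\infty$ and $\mu_i^s=0$ for all $i$. It is {\em regular} if, in addition, $\rho_i(x)>0$ for all $i$ and $x$.

\begin{theorem}\label{t:smooth}
Each regular state is the initial value of a global relaxed solution $\hat\sigma$ which is regular at all times, with $(\hat u,\hat z)\in C^1(\R;H^m)$ for every $m$. If $\sigma$ is any relaxed solution on a compact interval $I$, the quantity
$$\cH\doteq\|u-\hat u\|_{L^2}^2+\sum_i\Big(\|z_i-\hat z_i\|_{L^2}^2+\mu_i^s(\R)\Big)$$
satisfies $\cH(t)\le e^{C|t-s|}\cH(s)$ for $s,t\in I$, where $C$ depends on $\hat\sigma$, $I$ and the bound $M$ for $\sigma$. In particular, if $\sigma=\hat\sigma$ at one time, then $\sigma=\hat\sigma$ on $I$.
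\end{theorem}

\begin{proof}
{\bf 1.} From now on, $S_i$ denotes the expression in (\ref{Req}) with $R_j^2$ replaced by $E_j=|z_j|^2$. Consider the system
\begin{equation}\label{zsys}
u_t=-\sum_i\lambda_iR_ir_i\,,\qquad
z_{i,t}+\lambda_i(u)z_{i,x}=Q_i(u,z)\doteq-\tfrac12\kappa_iz_i^2+\tfrac12(\beta_i-\alpha_i)z_i+S_i\,,
\end{equation}
where $R_i={\rm Re}\,z_i$. This is a symmetric hyperbolic system having zero as a solution. We use the following classical facts \cite[Chapter~2]{Majda}. Data in $H^\infty$ yield a local solution in $H^\infty$, which can be continued as long as its $C^1$ norm stays bounded. Smooth solutions are unique in domains of determinacy. The life span tends to infinity as the $H^2$ norm of the data tends to zero.

We check that the first relation in (\ref{Rdef}) is preserved. Set $p=\sum R_ir_i$, $v=-\sum\lambda_iR_ir_i$ and $q=u_x-p$. By (\ref{zsys}), the expression $p_t-v_x=\sum_i\cL_i(R_ir_i)$ is the sum of a term linear in $q$, a quadratic form in $R$, and
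$$\frac12\sum_j\rho_j^2\Big(\kappa_jr_j-\sum_{i\ne j}b_{ji}r_i\Big).$$
The last sum vanishes by (\ref{ident}). The quadratic form vanishes as well, because smooth solutions of (\ref{EL}) solve (\ref{zsys}) with $\rho=0$, $q=0$ and $p_t=v_x$. Hence $q_t=v_x-p_t$ is linear in $q$, and $q\equiv0$.

It follows that $\lambda_i(u)_x=\ell_i(u,z)\doteq\kappa_iR_i+\alpha_i$. The equations (\ref{zsys}) now give (\ref{Rrel}), (\ref{Erel}) and (\ref{rho}), with $\mu_i=|z_i|^2dx$. In particular, $\rho_i$ remains positive.

\step2 Suppose that the maximal time of existence $T$ is finite. The bounds (\ref{apr}) hold on $[0,T[$. Along an $i$-characteristic $x(t)$, for $j\ne i$,
$$
\frac d{dt}\int_{-\infty}^{x(t)}E_j\,dx=(\lambda_i-\lambda_j)E_j(t,x(t))+\int_{-\infty}^{x(t)}G_j\,dx .
$$
Hence $\int_0^TE_j(t,x(t))\,dt\le C$. The function $a_i\doteq|\kappa_i|+|\alpha_i|+|\beta_i|+|S_i|$ thus has a uniformly bounded integral along $i$-characteristics. From (\ref{zsys}) one computes
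$$
(\partial_t+\lambda_i\partial_x)\frac{1+|z_i|^2}{\rho_i}
=\frac{(\kappa_i+2S_i)R_i+\frac12(\beta_i-\alpha_i)(|z_i|^2-1)}{\rho_i}\le a_i\,\frac{1+|z_i|^2}{\rho_i}\,.
$$
Since $|z_i|\le(1+|z_i|^2)/\rho_i$, Gronwall's lemma shows that $z$ is bounded on $[0,T[\,\times[-a,a]$ for every $a$.

Next, multiply the data for (\ref{zsys}) by $1-\chi(x/a)$. For $a$ large the new data are small in $H^2$, so the new solution is smooth on $[0,T]$. It agrees with the original one for $|x|$ large. Therefore $z$ is bounded on $[0,T[\,\times\R$, and so is $u_x=p$. Differentiating (\ref{zsys}), we find a linear diagonal system for $z_x$ with bounded coefficients and bounded forcing. Thus $z_x$ is bounded too, a contradiction. Negative times are treated in the same way.

\step3 The stability estimate is a relative energy argument, as in \cite{Daf}. We regard $z_i$ as a vector in $\R^2$, and mark with a hat all quantities related to $\hat\sigma$. Both solutions have constant energy. Hence, in the sense of distributions,
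\begin{equation}\label{H1}
\cH'=\frac d{dt}\|u-\hat u\|_{L^2}^2-2\frac d{dt}\int\sum_iz_i\cdot\hat z_i\,dx .
\end{equation}
The first term is $O(\cH)$ by (\ref{Rdef}). By (\ref{Rrel}) and (\ref{rho}), $\cL_iz_i=Q_i+\ell_iz_i$ up to a measure bounded by $C\sum_j\mu_j^s$. Therefore
$$
\frac d{dt}\int z_i\cdot\hat z_i\,dx=\int\Big\{(Q_i+\ell_iz_i)\cdot\hat z_i+z_i\cdot\hat Q_i+(\lambda_i-\hat\lambda_i)\,z_i\cdot\hat z_{i,x}\Big\}dx+O(\cH).
$$
In the last product we replace $z_i$ by $\hat z_i$, with an error $O(\cH)$, and integrate by parts. The sum of the integrands becomes
\begin{equation}\label{Psi1}
\Psi\doteq\sum_i\Big\{(Q_i+\ell_iz_i)\cdot\hat z_i+z_i\cdot\hat Q_i-\tfrac12(\ell_i-\hat\ell_i)|\hat z_i|^2\Big\}.
\end{equation}
For all $(u,z)$ one has $\sum_i(z_i\cdot Q_i+\frac12\ell_i|z_i|^2)=\frac12\sum_i(\beta_iE_i+2S_iR_i)=0$. Subtracting this identity at $(u,z)$ and at $(\hat u,\hat z)$, we get
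\begin{equation}\label{Psi2}
\Psi=-\sum_i\Big\{(Q_i-\hat Q_i)\cdot(z_i-\hat z_i)+\tfrac12\ell_i|z_i-\hat z_i|^2\Big\}.
\end{equation}
Consequently $|\Psi|\le C(|u-\hat u|^2+|z-\hat z|^2)$. Indeed, for $|z-\hat z|\le1$ this follows from (\ref{Psi2}), while for $|z-\hat z|\ge1$ it follows from (\ref{Psi1}), which has degree two in $z$. By (\ref{H1}), $\cH$ is absolutely continuous and $|\cH'|\le C\cH$.
\end{proof}

\section{Limits with one oscillating family}

\begin{definition}
A sequence of states $\sigma^k$ converges {\bf admissibly} to $\sigma$ if $\sigma^k\wto\sigma$ and there is an index $i_0$ such that $\rho_j^k\wto\rho_j$ weakly in $L^2$, for all $j\ne i_0$.
\end{definition}

In other words, only the family $i_0$ may acquire a new absolutely continuous defect in the limit. We show that this property propagates in time.

\begin{theorem}\label{t:comp}
Let $\sigma^k$ be global relaxed solutions. Assume that $s_k\to s$ and that $\sigma^k(s_k)\to\sigma_*$ admissibly. Then there exist a subsequence and a global relaxed solution $\sigma$, with $\sigma(s)=\sigma_*$, such that
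$$t_k\to t\qquad\Longrightarrow\qquad\sigma^k(t_k)\to\sigma(t)\quad\hbox{admissibly, with the same index }i_0\,.$$
\end{theorem}

\begin{proof}
{\bf 1.} After time translations we can assume $s_k=s=0$. The bounds of Lemma~\ref{l:apr} are uniform in $k$. By (\ref{Rrel}), (\ref{rho}) and (\ref{apr}), the maps $t\mapsto(u^k,R_i^k,\rho_i^k,\mu_i^k)$ are equicontinuous in the sense of distributions. By (\ref{tight}) the measures are tight, uniformly for bounded $t$. Taking a subsequence, we obtain a path $\sigma$ and functions $\bar\rho_i\ge0$, weakly continuous in $L^2$, such that
$$\sigma^k(t_k)\wto\sigma(t),\qquad\rho_i^k(t_k)\wto\bar\rho_i(t)\qquad\hbox{whenever }t_k\to t .$$
By convexity $\mu_i(t)\ge(R_i^2+\bar\rho_i^2)\,dx$. We can thus define
$$D_i\doteq(E_i-R_i^2-\bar\rho_i^2)^{1/2}.$$
By assumption, $D_j(0)=0$ for $j\ne i_0$. The bound on $G_i^k$ in (\ref{apr}) shows that $\cL_i\mu_i$ is a source.

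\step2 We use the div-curl lemma, combined with Murat's lemma, in the following form \cite{Evans}. Let $(a^k,b^k)$ and $(\tilde a^k,\tilde b^k)$ converge weakly$^*$ in $L^\infty_{loc}$ to $(a,b)$ and $(\tilde a,\tilde b)$. If $a^k_t+b^k_x$ and $\tilde a^k_t+\tilde b^k_x$ are locally bounded sequences of measures, then $a^k\tilde b^k-b^k\tilde a^k\wto a\tilde b-b\tilde a$.

For $h\in C^1_c(\R^2)$, Lemma~\ref{l:chain} shows that $h(z_i^k)_t+(\lambda_i(u^k)h(z_i^k))_x$ is a locally bounded sequence of measures. If $i\ne j$, the difference $(\lambda_i-\lambda_j)(u^k)$ converges locally uniformly to a nonvanishing function. Hence the weak limit of $h(z_i^k)\tilde h(z_j^k)$ is the product of the weak limits.

Let $\la\cdot\ra$ denote the average w.r.t.~the Young measure generated by a subsequence of $(z_1^k,\dots,z_N^k)$, and let $\zeta_1,\dots,\zeta_N$ be the coordinates. We have shown that, for a.e.~$(t,x)$, the variables $\zeta_i$ are pairwise independent. Moreover $\la\zeta_i\ra=R_i+{\rm i}\bar\rho_i$ and $\la|\zeta_i|^2\ra\le E_i$. The fluctuation $\delta_i\doteq{\rm Re}\,\zeta_i-R_i$ thus satisfies $\la\delta_i^2\ra\le D_i^2$.

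\step3 Let $i,j,l$ be distinct. By (\ref{apr}), the products $z_i^kz_j^k$ are bounded in $L^2$ on each strip. The products $R_i^kR_j^kR_l^k$ are bounded in $L^{4/3}$, because
$$|R_iR_jR_l|^{4/3}\le(E_iE_j)^{1/3}(E_jE_l)^{1/3}(E_iE_l)^{1/3}.$$
Their weak limits are therefore given by the Young measure. By pairwise independence,
$$
R_i^kR_j^k\wto R_iR_j\,,\qquad\rho_i^kR_j^k\wto\bar\rho_iR_j\,,\qquad R_i^kR_j^kR_l^k\wto R_iR_jR_l+\la\delta_i\delta_j\delta_l\ra,
$$
\begin{equation}\label{triple}
|\la\delta_i\delta_j\delta_l\ra|\le\la\delta_i^2\ra^{1/2}\la\delta_j^2\delta_l^2\ra^{1/2}\le D_iD_jD_l\,.
\end{equation}
We can now pass to the limit in (\ref{Rrel}) and (\ref{rho}). It follows that $\sigma$ is balanced and that $\cL_i\bar\rho_i=\frac12(\alpha_i+\beta_i)\bar\rho_i$. By Lemma~\ref{l:trace}, the limit satisfies (\ref{Erel}) with the additional term $2J_i$, where $J_i\doteq\sum_{j<l,\ j,l\ne i}\gamma_{ijl}\la\delta_i\delta_j\delta_l\ra$.

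\step4 Lemma~\ref{l:def} and (\ref{triple}) yield
$$|\cL_iD_i|\le C\sum_{l\ne i}D_iE_l^{1/2}+C\sum_{j<l}D_jD_l\,.$$
In each product $D_jD_l$, one index differs from $i_0$, and the other factor is bounded by the square root of its energy density. Hence Lemma~\ref{l:gron} applies with ${\mathcal J}=\{j\,;\ j\ne i_0\}$. We conclude that $D_j(t)=0$, that is $\bar\rho_j(t)=\rho_j(t)$, for all $t$ and all $j\ne i_0$. By (\ref{triple}) all the $J_i$ vanish, so $\sigma$ is a relaxed solution.
\end{proof}

\begin{corollary}\label{c:ex}
Every state is the initial value of a global relaxed solution. Every relaxed solution on a compact interval extends to a global one.
\end{corollary}

\begin{proof}
Given a state, define regular states by $(u^k,v^k)=\eta_{1/k}*(u,v)$ and
$$\rho_i^k=\Big(\chi^2(x/k)\;\eta_{1/k}*(\mu_i-R_i^2\,dx)+k^{-1}e^{-x^2}\Big)^{1/2}.$$
The $\rho_i^k$ are bounded in $L^2$ and converge to $\rho_i$ almost everywhere. The convergence of the states is thus admissible, and Theorems~\ref{t:smooth} and~\ref{t:comp} apply. The second statement follows by concatenation.
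\end{proof}

We now describe how a defect is converted into oscillations. Given a smooth state $\sigma$ and an index $i$, let $\Pi_i^k\sigma$ be the smooth state defined by
\begin{equation}\label{osc}
\begin{gathered}
u^k\doteq u-\frac{\sqrt2}k\,\rho_i\cos(kx)\,r_i(u),\qquad v^k\doteq v-\sqrt2\,\rho_i\sin(kx)\,\lambda_i(u)r_i(u),\\
\rho_i^k\doteq0,\qquad\rho_j^k\doteq\rho_j\quad(j\ne i).
\end{gathered}
\end{equation}
Its amplitudes are
\begin{equation}\label{oscR}
R_j^k=R_j+\delta_{ij}\sqrt2\,\rho_i\sin(kx)+O(1/k)\qquad\hbox{in }L^2\cap L^\infty .
\end{equation}
Hence $\Pi_i^k\sigma\to\sigma$ admissibly as $k\to\infty$, with $i_0=i$.

For these data the amplitude $R_i^k$ may blow up. However, different phases of the oscillation do so at different times. As a result, little energy concentrates at any single time.

\begin{lemma}\label{l:conc}
Let $\hat\sigma$ be as in Theorem~\ref{t:smooth}, and let $\sigma^k$ be any global relaxed solutions with $\sigma^k(0)=\Pi_i^k\hat\sigma(0)$. Then, for every $T$,
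$$\lim_{k\to\infty}\ \sup_{|t|\le T}\Big(\mu_i^k(t)(\R)-\|R_i^k(t)\|_{L^2}^2\Big)=0 .$$
\end{lemma}

\begin{proof}
{\bf 1.} By (\ref{rho}) and Lemma~\ref{l:gron} we have $\rho_i^k\equiv0$. It thus suffices to show that $\mu_i^{k,s}(t_k)(\R)\to0$ whenever $t_k\to\tau$ in $[-T,T]$.

By Theorems~\ref{t:smooth} and~\ref{t:comp}, $\sigma^k(t_k)\to\hat\sigma(\tau)$ admissibly. For $j\ne i$ this gives $z_j^k\wto\hat z_j$ and $\|z_j^k\|_{L^2}^2+\mu_j^{k,s}(\R)\to\|\hat z_j\|_{L^2}^2$. Therefore, uniformly for $|t|\le T$,
\begin{equation}\label{strong}
z_j^k\to\hat z_j\ \hbox{ in }L^2,\qquad\mu_j^{k,s}(\R)\to0\qquad(j\ne i).
\end{equation}
We now drop the index $i$. By (\ref{strong}), $\alpha^k\to\hat\alpha$ and $\beta^k\to\hat\beta$ in $L^2$, while $S^k\to\hat S$ in $L^1$.

\step2 Consider the class of functions $H(t,x,\xi)$, $|t|\le T$, which are smooth for $\xi\in\R^2\setminus\{0\}$, even and homogeneous of degree two in $\xi$, and have bounded support in $x$. A Taylor expansion at $\xi=(0,1)$ gives a unique decomposition
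$$H(t,x,1,R)=H_2(t,x)R^2+H_1(t,x)R+h(t,x,R),$$
where, for $|R|$ large, $h$ is a smooth function of $(t,x,1/R)$ up to $1/R=0$. In particular $h$ and $(1+R^2)h_R$ are bounded. Define
$$
I^k(t;H)\doteq\int\Big\{H_2\hat E+H_1\hat R+h(t,x,R^k)\Big\}dx,
$$
$$
\D H\doteq H_t+\hat\lambda H_x+\nabla_\xi H\cdot\hat{\bf M}\xi,\qquad
\hat{\bf M}\doteq\begin{pmatrix}\hat\alpha/2&\hat\kappa/2\\ \hat S&\hat\beta/2\end{pmatrix}.
$$
The operator $\D$ preserves the class. We claim that, uniformly for $|t|\le T$,
\begin{equation}\label{kin}
I^k(t;H)-I^k(0;H)=\int_0^tI^k(s;\D H)\,ds+o(1).
\end{equation}
For $H=H_2\xi_2^2+H_1\xi_1\xi_2$, this is exactly the weak form of (\ref{Rrel}) and (\ref{Erel}) for $\hat\sigma$. It remains to consider $H=\xi_1^2\,h(t,x,\xi_2/\xi_1)$. In this case
\begin{equation}\label{DH}
\D H(t,x,1,R)=h_t+\hat\lambda h_x+\hat\kappa\big(Rh-\tfrac12R^2h_R\big)+\hat\alpha\big(h-\tfrac12Rh_R\big)+\tfrac12\hat\beta Rh_R+\hat Sh_R\,.
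\end{equation}
Apply Lemma~\ref{l:chain} to $(R^k,0,\mu^k)$ with the function $h\,\chi(E/K)$, and let $K\to\infty$. The terms containing $\chi'$ tend to zero. We find that the increment of $\int h(t,x,R^k)\,dx$ equals the integral of (\ref{DH}) at $R=R^k$, with the coefficients of $\sigma^k$ in place of those of $\hat\sigma$, up to an error bounded by $C\sum_{j\ne i}\int\mu_j^{k,s}(\R)\,dt$. By step~1, both this error and the effect of changing the coefficients are $o(1)$.

The function (\ref{DH}) grows at most linearly in $R$. Since $R^k\wto\hat R$, its integral at $R=R^k$ is $I^k(t;\D H)+o(1)$. This proves (\ref{kin}).

\step3 Fix $0\le\phi\in C_c^\infty(\R)$ and $a>0$. Let $H$ solve
$$\D H=0,\qquad H(\tau,x,\xi)=\phi(x)\,\frac{\xi_2^4}{\xi_2^2+a^2\xi_1^2}\,.$$
This function is constant along the solutions of $\dot x=\hat\lambda$, $\dot\xi=\hat{\bf M}\xi$. Hence it is nonnegative and belongs to the above class, and $H_2(\tau,\cdot)=\phi$. By the weak convergence of $\mu^k$ and $R^k$,
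$$
I^k(t_k;H)=\int H(t_k,x,1,R^k)\,dx+\int H_2\,d\mu^{k,s}(t_k)+o(1)\ge\int\phi\,d\mu^{k,s}(t_k)+o(1).
$$
In the same way, $I^k(0;H)=\int H(0,x,1,R^k)\,dx+o(1)$. From (\ref{kin}) and (\ref{oscR}) we deduce
\begin{equation}\label{avg}
\limsup_{k\to\infty}\int\phi\,d\mu^{k,s}(t_k)\le\frac1{2\pi}\int\!\!\int_0^{2\pi}H\big(0,x,1,\hat R(0,x)+\sqrt2\,\hat\rho(0,x)\sin\theta\big)\,d\theta\,dx .
\end{equation}
Here $H(0,x,\xi)=H(\tau,x_\tau,U(x)\xi)$, where the point $x_\tau$ and the invertible matrix $U(x)$ do not depend on $a$. As $a\to\infty$, $H(0,x,1,R)$ decreases to zero unless the first component of $U(x)(1,R)^T$ vanishes. For each $x$ this happens for at most one value of $R$. Since $\hat\rho(0,x)>0$, it happens for finitely many $\theta$. The right hand side of (\ref{avg}) thus tends to zero. In view of (\ref{tight}), the lemma is proved.
\end{proof}

\section{Construction of the generic flow}

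We can now prove the main result. Let $X_1$ be the space of all $(u,v)\in X$ such that $u_x$ and $v$ are continuous and vanish at infinity, with norm $\|(u,v)\|_X+\|u_x\|_{L^\infty}+\|v\|_{L^\infty}$.

\begin{theorem}\label{t:main}
Let {\bf (A)} hold. There exist a dense $G_\delta$ set $\G\subset X$ and a one-parameter group of maps $\Phi_t:\G\to\G$ with the following properties.
\begin{itemize}
\item[(i)] {\bf Existence.} For $d\in\G$, the curve $t\mapsto\Phi_td$ is a conservative solution of (\ref{EL}). It belongs to $C(\R;X)$, and its energy (\ref{energy}) is the same for all $t$.
\item[(ii)] {\bf Uniqueness.} Let $\sigma$ be a conservative solution, or any relaxed solution, on an interval $I$. If $\sigma(s)=d\in\G$ for some $s\in I$, then $\sigma(t)=\Phi_{t-s}d$ for all $t\in I$.
\item[(iii)] {\bf Stability.} Let $d\in\G$, and let $\sigma^k$ be conservative or relaxed solutions on a compact interval $I\ni0$. Assume that $(u^k,v^k)(0)\to d$ in $X$, and that the energies $\E$ of $\sigma^k$ converge to the energy of $d$ (this is automatic for pure initial states). Then
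$$\lim_{k\to\infty}\ \sup_{t\in I}\big\|(u^k,v^k)(t)-\Phi_td\big\|_{H^1\times L^2}=0 .$$
In particular, $(t,d)\mapsto\Phi_td$ is continuous on $\R\times\G$.
\end{itemize}
Moreover, $\G\cap X_1$ is a dense $G_\delta$ subset of $X_1$.
\end{theorem}

\begin{proof}
{\bf 1.} Using a countable family of test functions, fix a bounded distance on the set of states such that $\sigma^k\wto\sigma$ implies ${\rm dist}(\sigma^k,\sigma)\to0$. For a state $\sigma_0$ and an integer $m\ge1$, define
\begin{align*}
\Theta_m(\sigma_0)&\doteq\sup\Big\{{\rm dist}\big(\sigma(t),\tilde\sigma(t)\big)\,;\ \ \sigma(0)=\sigma_0,\ \ \tilde\sigma(s)=\sigma(s),\ \ |s|,|t|\le m\Big\},\\
\Delta_{i,m}(\sigma_0)&\doteq\sup\Big\{\mu_i(t)(\R)-\|R_i(t)\|_{L^2}^2\,;\ \ \sigma(0)=\sigma_0,\ \ |t|\le m\Big\},
\end{align*}
where $\sigma,\tilde\sigma$ range over global relaxed solutions. By Corollary~\ref{c:ex} these sets are nonempty. The first quantity measures the failure of uniqueness, at the initial time or at any other time. The second measures the energy defect.

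We claim that both are upper semicontinuous along admissible sequences. Let $\sigma_0^k\to\sigma_0$ admissibly, and choose $\sigma^k,\tilde\sigma^k,s_k,t_k$ attaining $\Theta_m(\sigma_0^k)$ up to $1/k$. Along a subsequence, $s_k\to s$ and $t_k\to t$. By Theorem~\ref{t:comp} we can assume that $\sigma^k$ converges to a relaxed solution $\sigma$ with $\sigma(0)=\sigma_0$, and that $\tilde\sigma^k(s_k)=\sigma^k(s_k)\to\sigma(s)$ admissibly. A second application of Theorem~\ref{t:comp} yields a limit $\tilde\sigma$ of the $\tilde\sigma^k$, with $\tilde\sigma(s)=\sigma(s)$. This shows that
\begin{equation}\label{usc}
\limsup_{k\to\infty}\Theta_m(\sigma_0^k)\le\Theta_m(\sigma_0),\qquad\limsup_{k\to\infty}\Delta_{i,m}(\sigma_0^k)\le\Delta_{i,m}(\sigma_0).
\end{equation}
The second inequality is proved like the first one, using the convergence of the total masses and the weak lower semicontinuity of the $L^2$ norm.

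\step2 Consider the sets of pure states
$${\mathcal O}_{i,m}\doteq\big\{d\in X\,;\ \ \Theta_m(d)+\Delta_{i,m}(d)<1/m\big\}.$$
Norm convergence of pure states is admissible. By (\ref{usc}), ${\mathcal O}_{i,m}$ is open.

To prove that it is dense, let $(u,v)\in C_c^\infty$ and $0<\delta\le1$. Let $\sigma_0$ be the regular state with these components $u,v$ and with $\rho_j=\delta e^{-x^2}$ for all $j$. By Theorem~\ref{t:smooth}, $\Theta_m(\sigma_0)=0$. List the families as $i_1,\dots,i_N$, starting with $i_1=i$. By (\ref{usc}) and Lemma~\ref{l:conc}, for $k_1$ large enough the state $\sigma_1\doteq\Pi_{i_1}^{k_1}\sigma_0$ satisfies
\begin{equation}\label{small}
\Theta_m+\Delta_{i,m}<1/m .
\end{equation}
Suppose that a smooth state $\sigma_{l-1}$ satisfying (\ref{small}) has been constructed. As $k\to\infty$, the states $\Pi_{i_l}^k\sigma_{l-1}$ converge admissibly to $\sigma_{l-1}$. By (\ref{usc}), we can choose $k_l$ so large that $\sigma_l\doteq\Pi_{i_l}^{k_l}\sigma_{l-1}$ still satisfies (\ref{small}).

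After $N$ steps all the $\rho_j$ are zero, so $\sigma_N$ is pure and lies in ${\mathcal O}_{i,m}$. By (\ref{osc}), if the $k_l$ are large, each step changes $(u,v)$ by at most $C\delta$ in the norm of $X_1$, with $C$ independent of $\delta$. Since $C_c^\infty$ is dense in both spaces, ${\mathcal O}_{i,m}$ is dense in $X$ and ${\mathcal O}_{i,m}\cap X_1$ is dense in $X_1$. By Baire's theorem,
$$\G\doteq\bigcap_{i,m}{\mathcal O}_{i,m}$$
is a dense $G_\delta$ in $X$, and $\G\cap X_1$ is a dense $G_\delta$ in $X_1$.

\step3 The quantities $\Theta_m$ and $\Delta_{i,m}$ are nondecreasing in $m$. Hence they all vanish on $\G$. In other words, $d\in\G$ if and only if $d=\sigma(0)$ for some global relaxed solution $\sigma$ such that
\begin{itemize}
\item $\sigma(t)$ is pure for every $t$;
\item no other global relaxed solution coincides with $\sigma$ at any time.
\end{itemize}
These two properties are invariant under time translations. Therefore $\Phi_td\doteq\sigma(t)$ belongs to $\G$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$. By Lemma~\ref{l:apr}, $\sigma$ is conservative and (\ref{energy}) is constant. Statement (ii) follows from Lemma~\ref{l:apr}(a) and Corollary~\ref{c:ex}, applied on compact subintervals of $I$.

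\step4 In (iii), we can assume by Corollary~\ref{c:ex} that the $\sigma^k$ are global. The initial states converge admissibly to $d$. Let $t_k\to t$. By Theorem~\ref{t:comp} and uniqueness, $\sigma^k(t_k)\wto\sigma(t)=\Phi_td$. Since this state is pure,
$$\limsup_{k\to\infty}\|R_i^k(t_k)\|_{L^2}^2\le\lim_{k\to\infty}\mu_i^k(t_k)(\R)=\|R_i(t)\|_{L^2}^2\,.$$
Hence $R_i^k(t_k)\to R_i(t)$ strongly in $L^2$. By (\ref{Rdef}), the same holds for $u_x^k(t_k)$ and $v^k(t_k)$. Integrating $v^k$ in time we also obtain $u^k(t_k)\to u(t)$ in $L^2$. Applied to the constant sequence $\sigma^k=\sigma$, this gives the continuity in (i). For a general sequence, it then gives the uniform convergence in (iii).
\end{proof}

By (iii), for $d\in\G$ the smooth solutions of Theorem~\ref{t:smooth} converge to $\Phi_td$ in the energy norm, as their data tend to $d$ and all $\rho_i(0)$ tend to zero in $L^2$. No subsequence is needed, and the limit does not depend on how the approximation is chosen.

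We conclude with the director field (\ref{LC}). Its speeds $\pm c_1,\pm c_2$ are distinct if $k_1\ne k_2$, except at the poles $\sin\varphi=0$. Fix $\bar\varphi\in\,]0,\pi[$, set $u=(\varphi-\bar\varphi,\psi)$, and let ${\mathcal U}\subset X$ be the open set of data with $0<\varphi<\pi$.

\begin{corollary}\label{c:LC}
Assume that the splay and twist constants in (\ref{LC}) are different. For a dense $G_\delta$ set of data in ${\mathcal U}$, there is a unique maximal conservative solution with $0<\varphi<\pi$. It is continuous with values in $X$, and can be continued as long as $\sin\varphi$ stays bounded away from zero. On compact subintervals of its domain, it is stable in the sense of Theorem~\ref{t:main}(iii).
\end{corollary}

\begin{proof}
For $m\ge1$, let $\vartheta_m$ be a smooth function with values in a compact subset of $]0,\pi[$, equal to the identity on $[1/m,\pi-1/m]$. Replacing $\varphi$ by $\vartheta_m(\varphi)$ in the coefficients of (\ref{LC}), we obtain a system which satisfies {\bf (A)}. Let $\G_m$ be the set given by Theorem~\ref{t:main}, and take data in ${\mathcal U}\cap\bigcap_m\G_m$.

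Along any path, $t\mapsto u(t)$ is continuous in the sup norm. On a compact time interval, a solution with $0<\varphi<\pi$ thus solves the modified system for all large $m$. Existence, uniqueness and continuation now follow from Theorem~\ref{t:main}(i)--(ii).

For the stability, choose $m$ so that the reference solution satisfies $2/m\le\varphi\le\pi-2/m$ on the given interval. A nearby solution solves the modified system until $\varphi$ first reaches $1/m$ or $\pi-1/m$. From that time on, it can be prolonged as a relaxed solution of the modified system. By Theorem~\ref{t:main}(iii), these values are never reached if the data are close enough, and the convergence follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} G.~Al\`\i\ and J.~K.~Hunter, Orientation waves in a director field with rotational inertia, {\it Kinet. Relat. Models} {\bf 2} (2009), 1--37.

\bibitem{Bony} J.-M.~Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, {\it Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1987).

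\bibitem{BC0} A.~Bressan and G.~Chen, Generic regularity of conservative solutions to a nonlinear wave equation, {\it Ann. Inst. H.~Poincar\'e Anal. Non Lin\'eaire} {\bf 34} (2017), 335--354.

\bibitem{BC} A.~Bressan and G.~Chen, Lipschitz metrics for a class of nonlinear wave equations, {\it Arch. Ration. Mech. Anal.} {\bf 226} (2017), 1303--1343.

\bibitem{BCZ} A.~Bressan, G.~Chen and Q.~Zhang, Unique conservative solutions to a variational wave equation, {\it Arch. Ration. Mech. Anal.} {\bf 217} (2015), 1069--1101.

\bibitem{BZ} A.~Bressan and Y.~Zheng, Conservative solutions to a nonlinear variational wave equation, {\it Comm. Math. Phys.} {\bf 266} (2006), 471--497.

\bibitem{CCD} H.~Cai, G.~Chen and Y.~Du, Uniqueness and regularity of conservative solution to a wave system modeling nematic liquid crystal, {\it J. Math. Pures Appl.} {\bf 117} (2018), 185--220.

\bibitem{CCDS} H.~Cai, G.~Chen, Y.~Du and Y.~Shen, Uniqueness of conservative solutions to a one-dimensional general quasilinear wave equation through variational principle, arXiv:2007.14582.

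\bibitem{CCS} H.~Cai, G.~Chen and Y.~Shen, Lipschitz optimal transport metric for a wave system modeling nematic liquid crystals, arXiv:2304.11535.

\bibitem{CZZ} G.~Chen, P.~Zhang and Y.~Zheng, Energy conservative solutions to a nonlinear wave system of nematic liquid crystals, {\it Commun. Pure Appl. Anal.} {\bf 12} (2013), 1445--1468.

\bibitem{CI} A.~Constantin and R.~Ivanov, On an integrable two-component Camassa--Holm shallow water system, {\it Phys. Lett. A} {\bf 372} (2008), 7129--7132.

\bibitem{Daf} C.~M.~Dafermos, The second law of thermodynamics and stability, {\it Arch. Rational Mech. Anal.} {\bf 70} (1979), 167--179.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, {\it Invent. Math.} {\bf 98} (1989), 511--547.

\bibitem{Evans} L.~C.~Evans, {\it Weak Convergence Methods for Nonlinear Partial Differential Equations}, CBMS Regional Conference Series 74, Amer. Math. Soc., 1990.

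\bibitem{GHZ} R.~T.~Glassey, J.~K.~Hunter and Y.~Zheng, Singularities of a variational wave equation, {\it J. Differential Equations} {\bf 129} (1996), 49--78.

\bibitem{GHR} K.~Grunert, H.~Holden and X.~Raynaud, Global solutions for the two-component Camassa--Holm system, {\it Comm. Partial Differential Equations} {\bf 37} (2012), 2245--2271.

\bibitem{GR} K.~Grunert and A.~Reigstad, A regularized system for the nonlinear variational wave equation, arXiv:2008.13003.

\bibitem{HR} H.~Holden and X.~Raynaud, Global semigroup of conservative solutions of the nonlinear variational wave equation, {\it Arch. Ration. Mech. Anal.} {\bf 201} (2011), 871--964.

\bibitem{JMR} J.-L.~Joly, G.~M\'etivier and J.~Rauch, Trilinear compensated compactness and nonlinear geometric optics, {\it Ann. of Math.} {\bf 142} (1995), 121--169.

\bibitem{Lions} P.-L.~Lions, {\it Mathematical Topics in Fluid Mechanics, Vol.~1: Incompressible Models}, Oxford University Press, 1996.

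\bibitem{Majda} A.~Majda, {\it Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{MS} G.~M\'etivier and S.~Schochet, Trilinear resonant interactions of semilinear hyperbolic waves, {\it Duke Math. J.} {\bf 95} (1998), 241--304.

\bibitem{ZZ03} P.~Zhang and Y.~Zheng, Weak solutions to a nonlinear variational wave equation, {\it Arch. Ration. Mech. Anal.} {\bf 166} (2003), 303--319.

\bibitem{ZZ10} P.~Zhang and Y.~Zheng, Conservative solutions to a system of variational wave equations of nematic liquid crystals, {\it Arch. Ration. Mech. Anal.} {\bf 195} (2010), 701--727.

\bibitem{ZZ12} P.~Zhang and Y.~Zheng, Energy conservative solutions to a one-dimensional full variational wave system, {\it Comm. Pure Appl. Math.} {\bf 65} (2012), 683--726.

\end{thebibliography}
\end{document}
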